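\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{theorem*}{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Bo}[1]{{\mathbf #1}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\sacl}{\operatorname{sacl}}
\newcommand{\Tri}{\operatorname{Tri}}

\begin{document}

\title[Extension of Aut-invariant quasimorphisms]{Extension of Aut-invariant quasimorphisms on free and surface groups}
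\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{free groups, mapping class groups, invariant quasimorphisms, bounded cohomology}

\begin{abstract}
Let $G$ be a free group $\Bo F_n$ or a surface group $\Bo\Gamma_g$.
Restricting a homogeneous quasimorphism on $\Aut(G)$ to the inner automorphisms produces an $\Aut(G)$-invariant quasimorphism on $G$.
We prove that every invariant homogeneous quasimorphism arises in this way.
This solves the extension problem for $\Aut(\Bo F_n)$ and for the Birman exact sequence.
We also bound the defect of the extension, independently of the genus in the case of surfaces.
It follows that stable autocommutator length on $G$ is bi-Lipschitz equivalent to stable commutator length in $\Aut(G)$,
and that the third bounded cohomology of $\Out(G)$ embeds in that of $\Aut(G)$.
\end{abstract}

\maketitle

\section{Introduction.}

Let $G$ be a group. A function $q\colon G\to\Bo R$ is a \textbf{quasimorphism} if its \textbf{defect}
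$$
D(q)=\sup_{x,y\in G}|q(x)+q(y)-q(xy)|
$$
is finite. It is \textbf{homogeneous} if it restricts to a homomorphism on every cyclic subgroup.
We write $Q(G)$ for the space of homogeneous quasimorphisms.
The group $\Aut(G)$ acts on $Q(G)$, and inner automorphisms act trivially.
We denote by $\Stab(q)<\Aut(G)$ the stabilizer of $q$.

Throughout the paper $G$ is either the free group $\Bo F_n$ of rank $n\geq 2$,
or the fundamental group $\Bo\Gamma_g$ of a closed orientable surface of genus $g\geq 2$.
We identify $G$ with its group of inner automorphisms and obtain the sequence
\begin{equation}\label{eq:sequence}
1\to G\to\Aut(G)\to\Out(G)\to 1.
\end{equation}
For $G=\Bo\Gamma_g$ this is the Birman exact sequence of the extended mapping class group.

Brandenbursky and Marcinkowski \cite{BM} constructed invariant quasimorphisms on $G$
by restricting quasimorphisms from $\Aut(G)$ and from its subgroups.
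In this way they answered a question of Ab\'ert for $\Bo F_2$.
Fournier-Facio and Wade \cite{FFW} combined the same method with the work of Genevois and Horbez \cite{GH},
and obtained infinite dimensional spaces of $\Aut$-invariant quasimorphisms on all non-elementary hyperbolic groups.

We ask whether this method misses anything: \emph{does every $\Aut(G)$-invariant homogeneous quasimorphism on $G$ extend to $\Aut(G)$?}
This is the \textbf{extension problem} for invariant quasimorphisms, studied by Kawasaki, Kimura, Maruyama, Matsushita and Mimura
(see the survey \cite{survey}), in the case of the sequence \eqref{eq:sequence}.
For a general normal subgroup the answer is negative \cite{KK,KKMMM}. It is known to be positive if
\begin{itemize}
\item the sequence virtually splits \cite{KKMM}, or
\item the groups $H^2$, $H^2_b$ and $H^3_b$ of the quotient, with real coefficients, vanish \cite{KKMMM}, or
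\item the quotient is hyperbolic \cite{Tao}.
\end{itemize}
The first condition holds for $\Bo F_2$ and $\Bo\Gamma_2$, and fails for $\Bo\Gamma_g$ when $g\geq 4$ \cite{CS}.
For $n,g\geq 3$ the group $\Out(G)$ is not hyperbolic and $H^3_b(\Out(G))$ is infinite dimensional \cite{FPS}.
To our knowledge the problem was open for every $n\geq 3$ and every $g\geq 3$.

Our main result gives a positive answer in all cases (see Theorems \ref{thm:free} and \ref{thm:surface} in the text).
For $q\in Q(G)$, let $B(q)$ be the supremum of $|q|$ on primitive elements if $G=\Bo F_n$,
and on simple elements if $G=\Bo\Gamma_g$.

\begin{theorem*}\label{thm:T1}
Every $\Aut(G)$-invariant homogeneous quasimorphism $q$ on $G$ extends to a homogeneous quasimorphism $\widehat q$ on $\Aut(G)$ with
$$D(\widehat q)\leq C\,D(q).$$
Here $C$ depends only on $n$ if $G=\Bo F_n$, and $C=6$ if $G=\Bo\Gamma_g$.
More generally, every $q\in Q(G)$ with $B(q)<\infty$ extends to a homogeneous quasimorphism on $\Stab(q)$.
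\end{theorem*}

The second statement covers all quasimorphisms invariant under a finite index subgroup of $\Aut(G)$,
for instance under the mapping class group of the surface with a marked point.
As an application we prove the following (see Corollaries \ref{cor:scl} and \ref{cor:cohomology}).
Here $\sacl$ is the stable autocommutator length.

\begin{theorem*}\label{thm:T2}
For every $x\in G$ we have $\scl_{\Aut(G)}(x)\leq\sacl(x)\leq C\scl_{\Aut(G)}(x)$. Moreover, the sequence
$$
0\to H^2_b(\Out(G))\to H^2_b(\Aut(G))\to H^2_b(G)^{\Aut(G)}\to 0
$$
is exact, and the map $H^3_b(\Out(G))\to H^3_b(\Aut(G))$ is injective.
\end{theorem*}

The proofs take from \cite{BM} the embedding \eqref{eq:sequence} and the principle that
invariant quasimorphisms are bounded on primitive and on simple elements, and hence are controlled by the $\Aut$-invariant word norm.
There this principle gives lower bounds for the norm. Here we use it in the opposite direction.
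We lift loops from $\Out(G)$ to $\Aut(G)$ and show that the element of $G$ by which a lift fails to close up has small norm.

For free groups, this norm is at most linear in the length of the loop in the free splitting graph (Proposition~\ref{prop:prefix}).
We then apply an extension criterion, which is a variant of results of Tao \cite{Tao} and Neumann--Reeves \cite{NR}.
For surface groups we lift a triangle to $4g-4$ paths at once, using the complementary regions of a lamination,
and prove that the lifts fail to close up by \emph{simple} loops (Proposition~\ref{prop:holonomy}).
These two propositions are the new ingredients.

\section{Preliminaries}

\subsection{The primitive norm and simple elements.}
An element of $\Bo F_n$ is \textbf{primitive} if it belongs to a free basis.
The \textbf{primitive norm} $|x|_p$ is the least number of primitive elements whose product is $x$. It is $\Aut(\Bo F_n)$-invariant.
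An element of $\Bo\Gamma_g$ is \textbf{simple} if its conjugacy class is represented by a simple closed curve.

Fix a basis $a_1,\ldots,a_n$ of $\Bo F_n$ and put $A=\langle a_1,\ldots,a_{n-1}\rangle$.
The next lemma collects facts from \cite{BM}.

\begin{lemma}\label{lem:basic}
Let $q\in Q(G)$.
\begin{enumerate}[label=\alph*)]
\item If $\Stab(q)$ has finite index in $\Aut(G)$, then $B(q)<\infty$. If $\Stab(q)=\Aut(G)$, then $B(q)=0$.
\item If $G=\Bo F_n$, then $|q(x)|\leq (B(q)+D(q))\,|x|_p$ for all $x\neq 1$.
\item Every element of $Aa_n^{\pm1}A$ is primitive, and every $u\in A$ satisfies $|u|_p\leq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Primitive elements form one $\Aut(\Bo F_n)$-orbit, and simple elements form finitely many $\Aut(\Bo\Gamma_g)$-orbits.
This gives the first part of a). Every primitive element is inverted by an automorphism.
So is every simple element, since every simple closed curve is reversed by some homeomorphism, which may reverse the orientation of the surface.
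This gives the second part. Part b) follows from the definition of the defect.
Finally, an element of $Aa_n^{\pm1}A$ completes $a_1,\ldots,a_{n-1}$ to a basis, and $u=(ua_n)a_n^{-1}$.
\end{proof}

\subsection{Extensions and quasi-cocycles.}
Homogeneous quasimorphisms are constant on conjugacy classes.
If $f$ is any quasimorphism, then its \textbf{homogenization} $x\mapsto\lim_k f(x^k)/k$
is a homogeneous quasimorphism of defect at most $2D(f)$, see \cite[Chapter 2]{scl}.
Both of our extensions come from the following lemma.

\begin{lemma}\label{lem:cocycle}
Let a group $H$ act on a set $X$, let $N<H$ and $q\in Q(N)$.
Let $\beta\colon X\times X\to\Bo R$ be an $H$-invariant antisymmetric function such that
$$
|\beta(x,y)+\beta(y,z)+\beta(z,x)|\leq E\qquad\text{for all }x,y,z\in X.
$$
Assume that $u\mapsto\beta(x_0,ux_0)-q(u)$ is bounded on $N$ for some $x_0\in X$.
Then $q$ extends to $\widehat q\in Q(H)$ with $D(\widehat q)\leq 2E$.
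\end{lemma}

\begin{proof}
Put $f(h)=\beta(x_0,hx_0)$. The inequality for the triple $x_0$, $hx_0$, $hh'x_0$ says that $D(f)\leq E$.
Let $\widehat q$ be the homogenization of $f$. Since $f-q$ is bounded on $N$ and $q$ is homogeneous, $\widehat q|_N=q$.
\end{proof}

\section{Extension on free groups.}

In this section we let $\Aut(\Bo F_n)$ act on a Cayley graph with an infinite generating set.
The set is large enough to make the quotient by $\Bo F_n$ hyperbolic, and small enough for the graph to detect the primitive norm.

\subsection{Prefixes.}
Consider the subgroup
$$
K=\{\varphi\in\Aut(\Bo F_n)\colon\varphi(A)=A,\ \varphi(a_n)\in Aa_n^{\pm1}A\}
$$
and let $\mathcal S$ be the union of $K$ and the group of permutations of the basis.
By Nielsen's theorem $\mathcal S$ generates $\Aut(\Bo F_n)$. We denote the corresponding word norm by $\|\cdot\|$.

A \textbf{letter} is one of the elements $a_i^{\pm1}$.
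A \textbf{prefix} of $y\in\Bo F_n$ is an initial subword of the reduced expression of $y$.
Note that every edge path from $1$ to $y$ in the Cayley tree visits all prefixes of $y$.

\begin{proposition}\label{prop:prefix}
Let $\varphi\in\Aut(\Bo F_n)$ and let $x$ be a letter. Then every prefix $y$ of $\varphi(x)$ satisfies $|y|_p\leq 2\|\varphi\|+1$.
Consequently,
$$|w|_p\leq 3\|w\|\qquad\text{for all }w\in\Bo F_n,$$
where on the right $w$ is regarded as an inner automorphism.
\end{proposition}

\begin{proof}
Suppose first that $\varphi\in\mathcal S$. Then $\varphi(x)$ lies in $A$ or in $Aa_n^{\pm1}A$, and so does each of its prefixes.
By Lemma~\ref{lem:basic}~c) these prefixes have primitive norm at most $2$.

We proceed by induction on $k=\|\varphi\|$. The case $k=0$ is clear.
Write $\varphi=\varphi_1\psi$, where $\varphi_1\in\mathcal S$ and $\|\psi\|=k-1$, and let $\psi(x)=x_1\ldots x_m$ be reduced.
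The concatenation of the reduced words $\varphi_1(x_1),\ldots,\varphi_1(x_m)$ is an edge path from $1$ to $\varphi(x)$, so it visits $y$. Thus
$$y=\varphi_1(x_1\ldots x_j)\,u$$
for some $j<m$ and some prefix $u$ of $\varphi_1(x_{j+1})$.
The primitive norm is invariant under $\varphi_1$, and $x_1\ldots x_j$ is a prefix of $\psi(x)$. Hence
$$|y|_p\leq|x_1\ldots x_j|_p+|u|_p\leq(2k-1)+2.$$

Now let $w\neq 1$. Since $n\geq 2$, there is a letter $x$ such that the word $wxw^{-1}$ is reduced.
Then $w$ is a prefix of the image of $x$ under conjugation by $w$, and $|w|_p\leq 2\|w\|+1\leq 3\|w\|$.
\end{proof}

\subsection{The free splitting graph.}
The vertices of the \textbf{free splitting graph} $\mathcal{FS}_n$ are the Bass--Serre trees of one-edge free splittings of $\Bo F_n$,
up to equivariant isomorphism. Two vertices are adjacent if they are collapses of a common two-edge free splitting.
The group $\Out(\Bo F_n)$ acts on $\mathcal{FS}_n$ with finitely many orbits of vertices and edges.

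\begin{theorem}[Handel--Mosher \cite{HM}]\label{thm:HM}
The graph $\mathcal{FS}_n$ is connected and hyperbolic.
\end{theorem}

\begin{lemma}\label{lem:hyperbolic}
The Cayley graph of $\Out(\Bo F_n)$ with respect to the image of $\mathcal S$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $T_0$ be the tree of the HNN extension with vertex group $A$ and stable letter $a_n$.
For $1\leq k<n$, let $T_k$ be the tree of $\langle a_1,\ldots,a_k\rangle*\langle a_{k+1},\ldots,a_n\rangle$.
Every vertex of $\mathcal{FS}_n$ lies in the orbit of one of these trees.

We claim that their stabilizers are bounded in the Cayley graph.
An outer automorphism fixing $T_0$ has a representative which fixes the vertex $v\in T_0$ with stabilizer $A$.
The set of neighbors of $v$ is $Aa_n^{\pm1}v$, so this representative belongs to $K$. Conversely, $K$ fixes $T_0$.
An outer automorphism fixing $T_k$, $k\geq 1$, has a representative which preserves or swaps the two factors.
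It is a product of a permutation of the basis, an automorphism of the first factor, and an automorphism of the second factor.
The second of these lies in $K$, and the third is conjugated into $K$ by a permutation. This proves the claim.

The orbit map $\varphi\mapsto\varphi T_0$ is Lipschitz and coarsely onto.
If $\varphi T_i$ and $\psi T_j$ are equal or adjacent, then $\varphi^{-1}\psi$ lies in one of finitely many double cosets
of the stabilizers of $T_i$ and $T_j$. By the claim it has bounded length.
Thus the orbit map is a quasi-isometry, and we apply Theorem~\ref{thm:HM}.
\end{proof}

\subsection{Actions with a hyperbolic quotient.}
The next proposition is a variant of Tao's extension theorem \cite{Tao}.
The idea of maximizing a weight penalized by length goes back to Neumann--Reeves \cite{NR} and Epstein--Fujiwara \cite{EF}.
We include a proof of the form that we need.

\begin{proposition}\label{prop:criterion}
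Let a group $H$ act on a connected graph $X$ with path metric $d$, and let $N$ be a normal subgroup of $H$ such that $X/N$ is $\delta$-hyperbolic.
Let $q\in Q(N)$ be invariant under conjugation by $H$. Assume that there is $L>0$ with
$$D(q)\leq L\qquad\text{and}\qquad|q(u)|\leq L\,d(x,ux)$$
for all $u\in N$ and all vertices $x$. Then $q$ extends to $\widehat q\in Q(H)$ with $D(\widehat q)\leq C_\delta L$, where $C_\delta$ depends only on $\delta$.
\end{proposition}

\begin{proof}
After rescaling we may assume that $L=1$. We write $\bar x$ for the image of a vertex $x$ in $X/N$. For vertices $x,z$ define
$$
f(x,z)=\sup_{u\in N}\big(q(u)-3\,d(ux,z)\big).
$$
For all $u,w\in N$ we have
\begin{equation}\label{eq:lip}
q(u)\leq q(w)+q(w^{-1}u)+1\leq q(w)+d(wx,ux)+1.
\end{equation}
Taking $w=1$ shows that $f$ is finite. The inequality also shows that
\begin{equation}\label{eq:fiber}
q(w)\leq f(x,wx)\leq q(w)+1.
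\end{equation}
The function $f$ is $H$-invariant, because $q$ is.
Since $d(vux,z)\leq d(ux,y)+d(vy,z)$ and $q(vu)\geq q(u)+q(v)-1$ for $u,v\in N$, we get
\begin{equation}\label{eq:super}
f(x,z)\geq f(x,y)+f(y,z)-1.
\end{equation}

\textit{Step 1.} Given $x$ and $z$, choose $u\in N$ with $q(u)-3d(ux,z)\geq f(x,z)-1$, and a geodesic $ux=x_0,x_1,\ldots,x_m=z$.
Let $\gamma(x,z)$ be its projection, which is a path from $\bar x$ to $\bar z$. We show that it is a uniform quasi-geodesic.

Let $i<j$, and let $k$ be the distance from $\bar x_i$ to $\bar x_j$. Choose $v\in N$ with $d(vx_i,x_j)=k$. Then
$$|q(v)|\leq d(x_i,vx_i)\leq(j-i)+k,\qquad d(vux,z)\leq i+k+(m-j).$$
Comparing $u$ with $vu$ in the definition of $f$ gives
$$3(j-i-k)\leq q(u)-q(vu)+1\leq(j-i)+k+2.$$
Hence $j-i\leq 2k+1$.

\textit{Step 2.} Suppose that $\bar y$ lies within distance $R$ of $\gamma(x,z)$. Choose $i$ and $v\in N$ with $d(x_i,vy)\leq R$. Then
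$$f(x,y)\geq q(v^{-1}u)-3(i+R),\qquad f(y,z)\geq q(v)-3(R+m-i).$$
The sum is at least $q(u)-1-3m-6R\geq f(x,z)-6R-2$. Together with \eqref{eq:super} this gives
\begin{equation}\label{eq:additive}
|f(x,z)-f(x,y)-f(y,z)|\leq 6R+2.
\end{equation}

\textit{Step 3.} Put $\beta(x,z)=\frac12\big(f(x,z)-f(z,x)\big)$, and let $z_1,z_2,z_3$ be vertices.
By Step~1 and the Morse lemma there is a vertex $y$ such that $\bar y$ lies within $R=R(\delta)$ of all six paths $\gamma(z_i,z_j)$, $i\neq j$.
By \eqref{eq:additive}, $\beta(z_i,z_j)$ differs from $\beta(z_i,y)-\beta(z_j,y)$ by at most $6R+2$. Therefore
$$|\beta(z_1,z_2)+\beta(z_2,z_3)+\beta(z_3,z_1)|\leq 18R+6.$$
Finally $f(wx,x)=f(x,w^{-1}x)$, so \eqref{eq:fiber} yields $|\beta(x,wx)-q(w)|\leq\frac12$. Lemma~\ref{lem:cocycle} finishes the proof.
\end{proof}

\subsection{Extension of quasimorphisms bounded on primitive elements.}

\begin{theorem}\label{thm:free}
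For every $n\geq 2$ there is a constant $C_n$ with the following property.
If $q\in Q(\Bo F_n)$ and $B(q)<\infty$, then $q$ extends to $\widehat q\in Q(\Stab(q))$ with
$$D(\widehat q)\leq C_n\big(D(q)+B(q)\big).$$
\end{theorem}

\begin{proof}
We may assume that $L=3(B(q)+D(q))$ is positive, since otherwise $q=0$.
Let $X$ be the Cayley graph of $\Aut(\Bo F_n)$ with respect to $\mathcal S$.
The group $H=\Stab(q)$ acts on $X$ by left multiplication, and $X/\Bo F_n$ is hyperbolic by Lemma~\ref{lem:hyperbolic}.
Conjugating the inner automorphism $w$ by $\varphi$ gives the inner automorphism $\varphi(w)$. Thus $q$ is invariant under conjugation by $H$.
For the same reason, Proposition~\ref{prop:prefix} shows that at every vertex $\varphi$ of $X$
$$d(\varphi,w\varphi)=\|\varphi^{-1}(w)\|\geq\tfrac13|\varphi^{-1}(w)|_p=\tfrac13|w|_p.$$
By Lemma~\ref{lem:basic}~b) we have $|q(w)|\leq L\,d(\varphi,w\varphi)$, and Proposition~\ref{prop:criterion} applies.
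\end{proof}

\begin{remark}
The argument depends on the fact that proper free factors are bounded in the primitive norm.
The analog for surfaces is false: the complement of a simple closed curve carries non-simple elements,
and these are undistorted in the simple loops norm \cite{C-08,BM}.
Thus we cannot simply replace $\mathcal{FS}_n$ by the curve graph.
\end{remark}

\section{Extension on surface groups.}

If the Birman sequence virtually split, we could extend a quasimorphism by averaging over a multi-valued section, as in \cite{KKMM}.
In this section we average over the $4g-4$ complementary regions of a lamination instead.
In Subsection~\ref{sub:laminations} we match the regions of any two laminations, using the zeros of a quadratic differential.
(Such zeros also replace a section in Hamenst\"adt's work \cite{Ham} on signatures of surface bundles.)
In Subsection~\ref{sub:holonomy} we compose three such matchings, and in Subsection~\ref{sub:surface} we construct the extension.

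\subsection{Generic laminations.}\label{sub:laminations}
Let $S$ be a closed hyperbolic surface with fundamental group $\Bo\Gamma_g$, and let $\partial$ be the circle at infinity of $\Bo\Gamma_g$.
The group $\Aut(\Bo\Gamma_g)$ acts on $\partial$ by homeomorphisms, extending the action of $\Bo\Gamma_g$. Hence it acts on geodesic laminations of $S$.

We call a geodesic lamination \textbf{generic} if it is minimal and all its complementary regions are ideal triangles.
Generic laminations exist. An example is the stable lamination of a pseudo-Anosov map whose singularities are all three-pronged \cite{MS}.

For a generic $\lambda$, let $\Tri(\lambda)$ be the set of complementary triangles of its preimage in the universal cover.
We regard a triangle as a triple of points of $\partial$. The group $\Bo\Gamma_g$ acts freely on $\Tri(\lambda)$, with $4g-4$ orbits.
If $\Delta,\Delta'\in\Tri(\lambda)$ are distinct, then they have no common vertex, and $\Delta'$ lies in one component of $\partial\setminus\Delta$.
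We refer to \cite{CB} for these facts.

Two distinct generic laminations $\lambda$ and $\mu$, equipped with any transverse measures, jointly fill $S$.
By a theorem of Gardiner and Masur \cite{GM} they correspond to the horizontal and vertical foliations of a quadratic differential.
Let $P_{\lambda\mu}$ be the universal cover of $S$ with the singular flat metric of this differential.
It is a $\mathrm{CAT}(0)$ plane, and it is compactified to a closed disc by $\partial$.

Under the correspondence between foliations and laminations \cite{Levitt}, complementary regions correspond to
connected components of the union of singular leaves, and vertices of a region correspond to ends of the component.
In our case all regions are triangles. Therefore all zeros are simple, and there are no horizontal or vertical saddle connections.
Three horizontal and three vertical infinite rays, called \textbf{prongs}, emanate from each zero.
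Taking the endpoints of the horizontal prongs is an equivariant bijection from the set of zeros in $P_{\lambda\mu}$ onto $\Tri(\lambda)$.
The vertical prongs give a bijection onto $\Tri(\mu)$.

\begin{definition}
Two triples $\Delta,\Delta'\subset\partial$ \textbf{alternate} if each component of $\partial\setminus\Delta$ contains one point of $\Delta'$.
\end{definition}

\begin{lemma}\label{lem:matching}
Let $\lambda\neq\mu$ be generic. Then every $\Delta\in\Tri(\lambda)$ alternates with exactly one triangle $b_{\lambda\mu}(\Delta)\in\Tri(\mu)$.
The triangles $\Delta$ and $b_{\lambda\mu}(\Delta)$ correspond to the same zero in $P_{\lambda\mu}$.
\end{lemma}

\begin{proof}
Horizontal and vertical prongs alternate around a zero, and so do their endpoints. This proves existence.
Suppose that $\Delta'\in\Tri(\mu)$ alternates with $\Delta$.
Then each component of $\partial\setminus\Delta'$ meets only two components of $\partial\setminus\Delta$.
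Any other triangle in $\Tri(\mu)$ lies in one component of $\partial\setminus\Delta'$, so it does not alternate with $\Delta$.
\end{proof}

We let $b_{\lambda\lambda}$ be the identity. The maps $b_{\lambda\mu}$ are $\Bo\Gamma_g$-equivariant bijections, and $b_{\mu\lambda}=b_{\lambda\mu}^{-1}$.
Since they are determined by the topology of $\partial$, for every $\varphi\in\Aut(\Bo\Gamma_g)$ we have
\begin{equation}\label{eq:natural}
b_{\varphi\lambda,\varphi\mu}(\varphi\Delta)=\varphi\,b_{\lambda\mu}(\Delta).
\end{equation}

\subsection{Holonomy of three laminations.}\label{sub:holonomy}
Let $\lambda,\mu,\nu$ be generic. Their \textbf{holonomy} is the equivariant permutation
$$h=b_{\nu\lambda}\circ b_{\mu\nu}\circ b_{\lambda\mu}$$
of $\Tri(\lambda)$. It induces a permutation of the finite set $\Tri(\lambda)/\Bo\Gamma_g$.

\begin{proposition}\label{prop:holonomy}
Suppose that the class of $\Delta_0\in\Tri(\lambda)$ lies in a cycle of length $r$ of this permutation, and write $h^r(\Delta_0)=w\Delta_0$.
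Then $w\in\Bo\Gamma_g$ is trivial or simple.
\end{proposition}

If two of the laminations coincide, then $h$ is the identity. So we assume that they are distinct.
We work in $P=P_{\lambda\mu}$, and identify both $\Tri(\lambda)$ and $\Tri(\mu)$ with the set $Z\subset P$ of zeros.
Then $b_{\lambda\mu}$ is the identity of $Z$. For $\Delta\in\Tri(\nu)$ put
$$s(\Delta)=b_{\nu\mu}(\Delta)\in Z,\qquad t(\Delta)=b_{\nu\lambda}(\Delta)\in Z.$$
The maps $s,t\colon\Tri(\nu)\to Z$ are bijections and $h(s(\Delta))=t(\Delta)$.
The plan is to join $s(\Delta)$ to $t(\Delta)$ inside a flat representative of $\Delta$.

A geodesic line in $P$ separates it into two open half-planes, and the intersection of two geodesics is connected.
This has the following consequence.
\begin{itemize}
\item[$(*)$] Let $\ell$ and $\ell'$ be geodesic lines. If both endpoints of $\ell'$ lie in one of the two open arcs of $\partial$ determined by $\ell$,
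then $\ell'$ misses the open half-plane of $\ell$ which faces the other arc.
\end{itemize}

For each $\Delta\in\Tri(\nu)$ choose three geodesic lines in $P$ joining its vertices in pairs, and call them the \textbf{sides} of $\Delta$.
We make these choices equivariantly, which is possible since the action on $\Tri(\nu)$ is free.
The \textbf{outer half-plane} of a side is the open half-plane which faces away from the opposite vertex.

A ray from a point of $P$ to a point of $\partial$ is unique. Hence two sides of $\Delta$ are either disjoint, or they intersect in a ray
tending to their common vertex. This ray, without its initial point, is called a \textbf{tail}.
Two tails are disjoint, since otherwise some point would have two different rays to the third vertex.
Remove from $P$ the tails and the three outer half-planes, and call the remaining set $\Theta(\Delta)$.
If the three sides form a tripod, then $\Theta(\Delta)$ is a point, and we put $U(\Delta)=\emptyset$.
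Otherwise the sides without their tails form a Jordan curve in $P\cup\partial$. It bounds an open disc $U(\Delta)$, and $\Theta(\Delta)$ is the closure of $U(\Delta)$ in $P$.

\begin{lemma}\label{lem:disjoint}
The sets $U(\Delta)$, $\Delta\in\Tri(\nu)$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $\Delta\neq\Delta'$. There is a side $\ell$ of $\Delta$ whose outer half-plane faces the vertices of $\Delta'$.
By $(*)$ all sides of $\Delta'$ lie in the closure of this half-plane, and hence so does $U(\Delta')$.
The set $U(\Delta)$ lies in the other open half-plane of $\ell$.
\end{proof}

\begin{lemma}\label{lem:inside}
The zeros $s(\Delta)$ and $t(\Delta)$ belong to $\Theta(\Delta)$.
\end{lemma}

\begin{proof}
We treat $z=s(\Delta)$. For $t(\Delta)$ one uses horizontal prongs in place of vertical ones.

The three vertical prongs at $z$ cut $P$ into open sectors $V_1,V_2,V_3$.
The boundary of each $V_i$ is a geodesic line, because its angles at $z$ are $\pi$ and $2\pi$.
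The endpoints of these prongs alternate with $\Delta$. Thus we may label the vertices of $\Delta$
so that $v_i$ lies in the open arc at infinity of $V_i$.

Let $\rho_i$ be the ray from $z$ to $v_i$. It does not start along a vertical prong.
Indeed, a prong contains no zero other than $z$, so a geodesic which starts along it follows it forever, and its endpoint is not $v_i$.
The intersection of $\rho_i$ with the boundary of $V_i$ is connected, so
$$\rho_i\setminus\{z\}\subset V_i.$$
By $(*)$ the side of $\Delta$ opposite to $v_i$ misses $V_i$, and therefore misses $\rho_i\setminus\{z\}$.
As $\rho_i$ tends to $v_i$, the point $z$ is not in the outer half-plane of this side.

If a point lies in the tail at one vertex, then the rays from it to the other two vertices share an initial segment.
The rays $\rho_i$ meet only at $z$, so $z$ does not lie in a tail. Thus $z\in\Theta(\Delta)$.
\end{proof}

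\begin{proof}[Proof of Proposition~\ref{prop:holonomy}]
Let $\Delta\in\Tri(\nu)$ be such that $s(\Delta)\neq t(\Delta)$.
By Lemma~\ref{lem:inside} both points lie in the closure of the Jordan domain $U(\Delta)$.
Join $s(\Delta)$ to $t(\Delta)$ by an embedded arc whose interior lies in $U(\Delta)\setminus Z$, and choose these arcs equivariantly.
By Lemma~\ref{lem:disjoint} their interiors are pairwise disjoint.
In other words, every $z\in Z$ with $h(z)\neq z$ is joined to $h(z)$ by an arc, and the projections of these arcs to $S$
have embedded, pairwise disjoint interiors which avoid the zeros.

Let $z_0\in Z$ correspond to $\Delta_0$. If $h(z_0)=z_0$, then $w=1$.
Otherwise follow the arcs through the points $z_0,h(z_0),\ldots,h^r(z_0)=wz_0$.
The first $r$ of these points have distinct images in $S$.
Hence this path projects to a simple closed curve, and the curve represents the conjugacy class of $w$.
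\end{proof}

\subsection{Extension of quasimorphisms bounded on simple elements.}\label{sub:surface}

\begin{theorem}\label{thm:surface}
If $q\in Q(\Bo\Gamma_g)$ and $B(q)<\infty$, then $q$ extends to $\widehat q\in Q(\Stab(q))$ with
$$D(\widehat q)\leq 6D(q)+2B(q).$$
\end{theorem}

\begin{proof}
Put $m=4g-4$. A \textbf{frame} is a generic lamination $\lambda$ together with a set $\{\Delta_1,\ldots,\Delta_m\}$
of representatives of the $\Bo\Gamma_g$-orbits in $\Tri(\lambda)$. The group $\Aut(\Bo\Gamma_g)$ acts on the set of frames.

Let $x=(\lambda,\{\Delta_i\})$ and $y=(\mu,\{\Delta'_i\})$ be frames.
There are a unique permutation $\sigma$ and unique elements $u_i\in\Bo\Gamma_g$ such that
$$b_{\lambda\mu}(\Delta_i)=u_i\Delta'_{\sigma(i)}.$$
Define
$$\beta(x,y)=-\frac1m\sum_{i=1}^m q(u_i).$$
We check the hypotheses of Lemma~\ref{lem:cocycle} for $H=\Stab(q)$.

Exchanging $x$ and $y$ replaces the elements $u_i$ by their inverses, so $\beta$ is antisymmetric.
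By \eqref{eq:natural}, applying an automorphism $\varphi$ to both frames replaces $u_i$ by $\varphi(u_i)$, so $\beta$ is $H$-invariant.
If $y=wx$ with $w\in\Bo\Gamma_g$, then $\mu=\lambda$ and $u_i=w^{-1}$ for all $i$. Thus $\beta(x,wx)=q(w)$.

Let $z=(\nu,\{\Delta''_i\})$ be a third frame, and write
$$b_{\mu\nu}(\Delta'_i)=u'_i\Delta''_{\sigma'(i)},\qquad b_{\nu\lambda}(\Delta''_i)=u''_i\Delta_{\sigma''(i)}.$$
By equivariance the holonomy is given by
$$h(\Delta_i)=u_i\,u'_{\sigma(i)}\,u''_{\sigma'\sigma(i)}\,\Delta_{\tau(i)},\qquad\tau=\sigma''\sigma'\sigma.$$
The cycles of $\tau$ divide the $3m$ elements $u_i,u'_i,u''_i$ into families, a cycle of length $r$ having a family of $3r$ elements.
The ordered product of such a family is the element $w$ of Proposition~\ref{prop:holonomy}, so $|q(w)|\leq B(q)$.
Hence the sum of the values of $q$ on this family has absolute value at most
$$(3r-1)D(q)+B(q)\leq r\big(3D(q)+B(q)\big).$$
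The lengths of the cycles add up to $m$. Therefore
$$|\beta(x,y)+\beta(y,z)+\beta(z,x)|\leq 3D(q)+B(q),$$
and the theorem follows from Lemma~\ref{lem:cocycle}.
\end{proof}

Theorem~\ref{thm:T1} follows from Theorems \ref{thm:free} and \ref{thm:surface} together with Lemma~\ref{lem:basic}~a).

\begin{remark}
For surface groups the extension $\widehat q$ depends linearly on $q$.
For free groups our constant $C_n$ depends on the hyperbolicity constant in Lemma~\ref{lem:hyperbolic},
and we do not know whether it can be chosen independently of $n$.
\end{remark}

\section{Applications.}

In this section $C$ is the constant of Theorem~\ref{thm:T1}.

\subsection{Stable autocommutator length.}
An \textbf{autocommutator} is an element $\varphi(u)u^{-1}$, where $u\in G$ and $\varphi\in\Aut(G)$.
Autocommutators generate $G$. Indeed, they form an $\Aut(G)$-invariant set, and
a Nielsen automorphism or a Dehn twist exhibits a primitive element or a non-separating simple element as an autocommutator.
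The stabilization of the corresponding word norm is the \textbf{stable autocommutator length} $\sacl$, see \cite{FFW}.

In the group $\Aut(G)$ we have $\varphi(u)u^{-1}=[\varphi,u]$.
Thus $\sacl$ is the stable mixed commutator length of the pair $(\Aut(G),G)$.
The mixed Bavard duality theorem of Kawasaki, Kimura, Matsushita and Mimura \cite{KKMM} states that
\begin{equation}\label{eq:bavard}
\sacl(x)=\sup_q\frac{|q(x)|}{2D(q)},
\end{equation}
where $q$ ranges over the $\Aut(G)$-invariant elements of $Q(G)$ with $D(q)\neq 0$.

\begin{corollary}\label{cor:scl}
For every $x\in G$ we have
$$\scl_{\Aut(G)}(x)\leq\sacl(x)\leq C\scl_{\Aut(G)}(x).$$
\end{corollary}

\begin{proof}
The first inequality holds because autocommutators are commutators in $\Aut(G)$.
Let $q$ be as in \eqref{eq:bavard} and let $\widehat q$ be its extension. By the usual Bavard inequality \cite{scl},
$$|q(x)|=|\widehat q(x)|\leq 2D(\widehat q)\scl_{\Aut(G)}(x)\leq 2C\,D(q)\scl_{\Aut(G)}(x).$$
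Now the second inequality follows from \eqref{eq:bavard}.
\end{proof}

\subsection{Bounded cohomology.}
All coefficients below are real unless stated otherwise.
Recall that the kernel of $H^2_b(G)\to H^2(G)$ consists of the classes $[\delta q]$ with $q\in Q(G)$,
and that $[\delta q]=0$ exactly when $q$ is a homomorphism \cite{scl}.

\begin{lemma}\label{lem:invariant.class}
Every $\Aut(G)$-invariant class in $H^2_b(G)$ equals $[\delta q]$ for some $\Aut(G)$-invariant $q\in Q(G)$.
\end{lemma}

\begin{proof}
We have $H^2(\Bo F_n)=0$, and an orientation reversing automorphism acts on $H^2(\Bo\Gamma_g)$ by $-1$.
So an invariant class has the form $[\delta q]$ with $q\in Q(G)$, and
$$\kappa(\varphi)=q\circ\varphi-q$$
is a homomorphism $G\to\Bo R$ for every $\varphi\in\Aut(G)$.

Let $G=\Bo F_n$. After subtracting a homomorphism we may assume that $q$ vanishes on the basis.
If $\varphi$ permutes the letters, then $\kappa(\varphi)$ vanishes on the basis, so $\varphi$ fixes $q$.
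One such automorphism inverts $a_1a_2$, hence $q(a_1a_2)=0$.
It follows that $\kappa(\varphi)=0$ also for the Nielsen automorphism $a_1\mapsto a_1a_2$. These automorphisms generate $\Aut(\Bo F_n)$.

Let $G=\Bo\Gamma_g$. Then $\kappa$ defines a crossed homomorphism of $\Out(\Bo\Gamma_g)$ with values in $H^1(S)$.
Morita \cite{Morita} proved that $H^1(\MCG(S);H^1(S;\Bo Z))=0$.
The same holds with $H^1(S)$ as coefficients, and therefore also for the group $\Out(\Bo\Gamma_g)$, which contains $\MCG(S)$ with index two.
Thus $\kappa$ is principal, and $q$ becomes invariant after subtracting a homomorphism.
\end{proof}

\begin{corollary}\label{cor:cohomology}
The sequence
$$0\to H^2_b(\Out(G))\to H^2_b(\Aut(G))\to H^2_b(G)^{\Aut(G)}\to 0$$
is exact, and the map $H^3_b(\Out(G))\to H^3_b(\Aut(G))$ is injective.
\end{corollary}

\begin{proof}
By \cite[Chapter 12]{Monod}, the extension \eqref{eq:sequence} gives an exact sequence
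\begin{align*}
0\to H^2_b(\Out(G))\to H^2_b(\Aut(G))&\to H^2_b(G)^{\Aut(G)}\\
&\to H^3_b(\Out(G))\to H^3_b(\Aut(G)).
\end{align*}
By Lemma~\ref{lem:invariant.class} and Theorem~\ref{thm:T1}, every invariant class in $H^2_b(G)$ is the restriction of a class $[\delta\widehat q]$.
Thus the restriction map is onto, the next map is zero, and the last map is injective.
\end{proof}

\end{document}
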